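\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ran}{\operatorname{Ran}}
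\newcommand{\tr}{\operatorname{tr}}
\newcommand{\far}{\operatorname{far}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Relaxation to ionic ground states]{Relaxation to ionic ground states at all energies in the semi-relativistic Pauli-Fierz model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ spinless electrons with relativistic kinetic energy, minimally coupled to massless photons without infra-red cutoff and attracted by a point nucleus. The Coulomb coupling may take its critical value $2/\pi$. We determine what remains near the nucleus after a long time, for every initial state of every energy. However many electrons are ejected, each limit of the state of the remaining electrons and of the local field is a mixture of ground states of the corresponding ions. The charge is an arbitrary non-zero number. We assume the usual binding condition, and verify it for one electron at every charge and for atoms and positive ions at small charge. In the channel without ionization we also prove asymptotic completeness at all energies.
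\end{abstract}
\maketitle

\section{INTRODUCTION}

An atom struck by photons or electrons is excited, possibly loses some electrons, and radiates. One expects that whichever ion is left behind ends up in its ground state. The static half of this picture is well understood in quantum electrodynamics (QED) with an ultra-violet cutoff. For non-relativistic electrons ground states were constructed in \cite{BFS,GLL,LL}. For hydrogen-like atoms in the semi-relativistic Pauli-Fierz model this was done in \cite{KMS}, and K\"onenberg and Matte \cite{KM} reached the critical Coulomb coupling. They recall that square root Hamiltonians had entered QED through the dynamical half of the picture. Fr\"ohlich, Griesemer and Schlein \cite{FGS1} used the finite speed of the electron to construct asymptotic photon fields at all energies, and formulated relaxation to the ground state as a conjecture on asymptotic completeness.

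Completeness has been proved for perturbations of the harmonic oscillator \cite{Sp}, for massive or infra-red cutoff fields \cite{DG,FGS2}, and for the weakly coupled massless spin-boson model \cite{DGK}. For weakly coupled atoms and massless bosons it follows from an unproven bound on the boson number \cite{FS}, recently weakened to a necessary and sufficient condition \cite{GK}. These results concern confined systems or energies below the ionization threshold. Above the threshold, the analysis of the photoelectric effect in \cite{GZ} takes as an assumption that relaxation is the only alternative to ionization. We know of no result on the fate of the ion in an ionizing process.

In this article we treat all energies and all ionization channels, in the spinless model of \cite{FGS1} with $N$ electrons. We show that every long-time limit of the state near the nucleus is a mixture of ground states of the ions with $0,1,\dots,N$ electrons. This is a quantum and many-electron counterpart of the theorem of Komech and Spohn \cite{KS} on radiation damping of a classical charge. As there, we assume that the Fourier transform of the charge distribution has no zeros. We use neither Fermi's golden rule nor a Mourre estimate nor a bound on the photon number. We then show that the states from which no electron escapes are exactly the ground states with outgoing photons. This contains the completeness conjecture of \cite{FGS1} for the present model.

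The proof rests on a rigidity property. Since the total energy is finite, a long-time limit has neither incoming nor outgoing radiation. In Section~\ref{sec:rig} we show in three steps that such a state cannot be excited. First, causality and a gap in a frequency spectrum imply that no classical light pulse connects it with a state of lower energy. Second, light pulses can imitate an arbitrary space-time dependent change of the electron mass. Third, these changes generate all local observables. The first step adapts the analyticity arguments of axiomatic field theory \cite{SW}. The second combines Kapitza's averaging with the saturation idea of control theory \cite{AS,DN}. The limits need not lie in Fock space a priori, so we work with sequences of states. In Section~\ref{sec:relax} the ion is decoupled from the ejected electrons and the distant photons, and Section~\ref{sec:ac} treats completeness. The estimates on square roots are collected in Appendix~\ref{app}.

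Our results have the following limits. The light cone estimate does not cover the operators with spin studied in \cite{KM}, and we exclude a sharp ultra-violet cutoff. For two or more electrons and large charge, binding is a hypothesis. We do not describe the motion of the ejected electrons. Finally, we prove that the probability of keeping all $N$ electrons converges, but for $N\ge2$ we obtain the other channel probabilities only along subsequences.

The two principal statements are Theorem~\ref{thm:relax} (Relaxation of the residual ion) and Theorem~\ref{thm:ac} (Completeness in the bound channel).

\section{NOTATION}

The one-photon space is $\h=\{f\in L^2(\R^3,\mathbb C^3):k\cdot f(k)=0\}$. We put $\om(k)=|k|$ and $f_t=e^{-i\om t}f$, and $\h_\om$ is the space where $\|f\|_\om=\|(1+\om^{-1})^{1/2}f\|$ is finite. On the bosonic Fock space $\cF$ with vacuum $\Omega$ we have
\[
H_f=d\Gamma(\om),\quad \Theta=H_f+1,\quad \Phi(f)=a(f)+a^*(f),\quad W(f)=e^{i\Phi(f)},
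\]
and the standard bounds $\|\Phi(f)\xi\|\le2\|f\|_\om\|\Theta^{1/2}\xi\|$ and
\begin{equation}\label{Wcont}
\|(W(f)-W(g))\xi\|\le C(1+\|f\|)\|f-g\|_\om\|\Theta^{1/2}\xi\|.
\end{equation}
We write $\ba\xi$ for the function $k\mapsto a(k)\xi$. Operators on $\h$ act on it through $k$, so that $\|K\ba\xi\|^2=\la\xi,d\Gamma(K^*K)\xi\ra$. A unitary $u$ on $\h\oplus\h$ has a second quantization $\Gamma(u)$ on $\cF\otimes\cF$, and we set $u(s)=e^{-i\om s}ue^{i\om s}$.

Let $\tilde\om=2^i$ on $\{2^i\le\om<2^{i+1}\}$, $i\in\mathbb Z$. Fix an orthonormal basis $e_1,e_2,\dots$ of $\h$ with $\tilde\om e_\nu=\tilde\om_\nu e_\nu$. Let $\pi_m$ project onto the span $\h^m$ of $e_1,\dots,e_m$, and let $\cF^m$ be the Fock space over $\h^m$. We put $H_f^{>m}=d\Gamma(\tilde\om\pi_m^\perp)$. The matrix units of the occupation number basis of finitely many modes are integrals of Weyl operators,
\begin{equation}\label{units}
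|i\ra\la i'|=\int\varphi_{ii'}(v)W(v)\,dv,\qquad\varphi_{ii'}\ \text{a Schwartz function}.
\end{equation}

The electron positions and momenta are $X=(x_1,\dots,x_n)$ and $P=(p_1,\dots,p_n)$. The symbol $\chi$ denotes a smooth radial function with $0\le\chi\le1$, equal to $1$ on the unit ball and to $0$ outside the ball of radius $2$, and $\chi_R=\prod_j\chi(x_j/R)$. We put $r(x)=(100+x^2)^{1/2}$ and $\la t\ra=1+|t|$. A \emph{weight} is a real function $F$ on $\R^3$ with $|\nabla F|\le1/8$.

\section{THE SEMI-RELATIVISTIC PAULI-FIERZ MODEL}

We fix the following data.
\begin{itemize}
\item A charge $e\ne0$ and a Coulomb coupling $0<\gamma\le2/\pi$.
\item A real, exponentially decaying Schwartz function $\varrho$ whose Fourier transform has no zeros, for instance a Gaussian.
\item A real, even, bounded pair potential $U$ tending to zero at infinity, for instance the Coulomb repulsion of two smeared charges.
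\end{itemize}
With $P_k$ the projection onto $k^\perp$, let
\[
G_x(k)=e\,\hat\varrho(k)(2\om)^{-1/2}e^{-ik\cdot x}P_k,\qquad A(x)=\Phi(G_x).
\]
The three columns of $G_x$ belong to $\h_\om$. Put $\Pi_j=p_j+A(x_j)$ and $T_j=(\Pi_j^2+1)^{1/2}$. The ion with $n$ electrons has the Hamiltonian
\[
H_n=\sum_{j=1}^n\Big(T_j-\frac{\gamma}{|x_j|}\Big)+\sum_{i<j}U(x_i-x_j)+H_f
\]
in $\cH_n=L^2_{\rm a}(\R^{3n})\otimes\cF$, where $L^2_{\rm a}$ consists of the antisymmetric functions. In particular $H_0=H_f$. We drop the indices $n$ and $j$ when possible, and write $\xi_t=e^{-iHt}\xi$. Estimates involving a single electron are understood on the space without antisymmetry. All estimates persist if the Hilbert space is tensored with an auxiliary space.

Let $h_j$ be the Friedrichs extension of $(p_j^2+1)^{1/2}-\gamma/|x_j|$. As in \cite{KM}, the critical coupling is handled by the inequality of \cite{Fr,SSS}: for every $\delta>0$,
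\begin{equation}\label{frank}
|p|^{1/2}\le\delta\Big(|p|-\frac{2}{\pi|x|}\Big)+C_\delta\qquad\text{on }C_0^\infty(\R^3).
\end{equation}

\begin{proposition}\label{prop:form}
The form of $H_n$ on $C_0^\infty\otimes D(H_f)$ is semi-bounded. Its closure has the domain $\cQ$ of the form $\sum_jh_j+H_f$, with an equivalent norm $\|\cdot\|_\cQ$. For every $\delta>0$,
\begin{equation}\label{smallT}
T_j^{1/2}+|p_j|^{1/2}\le\delta H_n+C_\delta .
\end{equation}
The same holds, uniformly, if $G$ is replaced by coupling functions satisfying \eqref{adm}.
\end{proposition}

\begin{proof}
From $T^2\le C(p^2+\Theta)$ we get $T^{1/2}\le C(|p|^{1/2}+\Theta^{1/4})$. By \eqref{cmp} and \eqref{frank}, $T-(p^2+1)^{1/2}$ is therefore infinitesimally form bounded with respect to $h+H_f$.
\end{proof}

From now on $H_n$ is the self-adjoint operator of this form. By Lemma~\ref{lem:cone}, smooth functions $\eta(X)$ with bounded derivatives satisfy
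\begin{equation}\label{comm}
\|[H,\eta]\|\le C\sum_j(\|\nabla_j\eta\|_\infty+\|\Delta_j\eta\|_\infty).
\end{equation}
In particular, bounded functions of this kind preserve $D(H)$ and $\cQ$. The ground state energy and the ionization threshold are
\[
E_n=\inf\operatorname{spec}H_n,\qquad
\Sigma_n=\lim_{R\to\infty}\inf\{\la\xi,H_n\xi\ra:\|\xi\|=1,\ \xi=0\text{ for }|X|<R\}.
\]
The \emph{binding condition} is
\[
E_n<\Sigma_n.\tag{B$_n$}
\]
The next two propositions are versions for this model of known results \cite{Gr,MS,KM,HS,Zh}.

\begin{proposition}\label{prop:loc}
If $E'<\Sigma$ and $\mu>0$ is small, then $e^{\mu\sum_jr(x_j)}1(H\le E')$ is bounded from $\cH$ to $D(H)$.
\end{proposition}

\begin{proof}
Take a smooth partition $\eta^2+\bar\eta^2=1$ at scale $R$, with $\eta=0$ for $|X|<R$ and $\bar\eta$ compactly supported. By \eqref{comm}, $\tilde H=H+(\Sigma-E)\bar\eta^2\ge\Sigma-\ve$ for large $R$. With $P'=1(H\le E')$ and small $\ve$, differentiation of $e^{-s\tilde H}P'e^{sH}$ gives
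\[
P'=(\Sigma-E)\int_0^\infty e^{-s\tilde H}\bar\eta^2P'e^{sH}\,ds .
\]
Let $F=\mu\sum_jf_\Lambda(x_j)$, with $f_\Lambda$ as in \eqref{fL}. Lemma~\ref{lem:cone} gives $\|e^Fe^{-s\tilde H}e^{-F}\|\le e^{-s(\Sigma-\ve-n\mu^2)}$. Hence $e^FP'$ is bounded uniformly in $\Lambda$. So is $He^FP'$, because $e^FHe^{-F}-H$ is uniformly bounded.
\end{proof}

\begin{proposition}\label{prop:bind}
(i) Condition {\rm(B$_1$)} holds for every $e$.

(ii) If $0\le U(x)\le\gamma/(Z|x|)$, then {\rm(B$_n$)} holds for all $n<Z+1$ when $|e|$ is small.
\end{proposition}

\begin{proof}
(i) Clearly $\Sigma_1\ge E^0:=\inf\operatorname{spec}(T+H_f)$. Let $\eta_y(x)=c_\mu e^{-\mu r(x-y)}$ with $\int\eta_y^2\,dy=1$. For normalized $\xi$ in the core, Lemma~\ref{lem:cone} gives $\int\la\eta_y\xi,T\eta_y\xi\ra dy\le\la\xi,T\xi\ra+\mu^2$. We use $\eta_y\xi$ as a trial state for a nucleus at $y$ and integrate over $y$. This gives $E_1\le E^0+\mu^2-c\gamma\mu<E^0$ for small $\mu$.

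(ii) By \eqref{cmp}, $E_n$ and $\Sigma_n$ are continuous at $e=0$. So we may take $e=0$ and follow Zhislin. A partition of unity, \eqref{comm} and $U\ge0$ give $\Sigma_n\ge E_{n-1}+1$. By induction and Proposition~\ref{prop:loc}, there is a state of $n-1$ electrons in the ball of radius $R/2$ with energy $E_{n-1}+O(R^{-2})$. Add an electron in a radial state of scale $R$ supported in $R\le|x|\le2R$, and antisymmetrize. The supports exclude exchange terms. The added kinetic energy is $1+O(R^{-2})$, and by Newton's theorem the added potential energy is at most $-c/R$. Hence $E_n<E_{n-1}+1$.
\end{proof}

For non-relativistic electrons the analogue of (ii) holds at every charge \cite{LL}.

\section{PROPAGATION ESTIMATES AND ASYMPTOTIC FIELDS}

Asymptotic fields were constructed in \cite{FGS1} by means of Huygens' principle, following \cite{Bu}. We need uniform and exponential versions of that construction. Put $Q_R=\chi(H/R)\chi_R$, where $\chi$ also denotes the radial profile. Part (ii) of the next lemma is a maximal velocity bound of the type found in \cite{HSS}.

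\begin{lemma}\label{lem:prop}
Let $0<\mu\le1/8$, $r=r(x_j)$, $T=T_j$ and $\zeta_t=1/\cosh(\mu(r-t))$.

(i) We have $\|e^{\mu r}\xi_t\|\le e^{\mu|t|}\|e^{\mu r}\xi\|$. Moreover, $\int_\R\|T^{-1}\zeta_{t+s}\xi_t\|^2dt\le C\|\xi\|^2$ for all $s\in\R$.

(ii) For every $R$ there is $c<1$ such that $\|1_{|x_j|\ge c|t|}e^{-iHt}Q_R\|=O(|t|^{-\infty})$.
\end{lemma}

\begin{proof}
(i) We replace $r$ by $f_\Lambda$ and use Fatou's lemma at the end. Let $y=e^{2\mu(f_\Lambda-t-s)}$. By Lemma~\ref{lem:cone}, its Heisenberg derivative is
\[
\mathrm Dy=y^{1/2}(2Y-2\mu)y^{1/2}\le-\tfrac\mu4\,y^{1/2}T^{-2}y^{1/2}.
\]
This gives the first bound for $t>0$, and $t<0$ is analogous. It also gives
\[
\mathrm D(1+y)^{-1}=-(1+y)^{-1}(\mathrm Dy)(1+y)^{-1}\ge\tfrac{\mu}{16}\,\zeta T^{-2}\zeta,
\]
which we integrate over $t$.

(ii) Let $s$ be large, $\mu=K\log s/s$ and $F=\mu f_{Ls}$, with constants $K,L$. Let $g\in C_0^\infty(\R)$ equal $1$ on the support of $\chi(\cdot/R)$. Lemma~\ref{lem:cone} gives $\|e^FHe^{-F}-H\|\le2\mu$. Since also $e^F\le s^{KL}$,
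\[
\|e^Fg(H)e^{-F}-g(H)\|\le C\int|\hat g(t)|\min(e^{2\mu|t|}-1,\,2s^{KL})\,dt\longrightarrow0
\]
as $s\to\infty$. In the same way $\|e^FQ_R\|\le C$. The vector $v_t=e^Fe^{-iHt}Q_R\xi$ is fixed by $e^Fg(H)e^{-F}$. Hence, by \eqref{smallT},
\[
\tfrac12\|v_t\|\le\|g(H)v_t\|\le C\|T^{-1/4}v_t\|\le C\|T^{-1}v_t\|^{1/4}\|v_t\|^{3/4}.
\]
Now Lemma~\ref{lem:cone} gives $\frac{d}{dt}\|v_t\|^2=2\la v_t,Yv_t\ra\le2\mu(1-\delta)\|v_t\|^2$, with $\delta>0$ independent of $K$ and $L$. Take $c=1-\delta/3$, and $L$ so large that $f_{Ls}\ge(1-\delta/2)s$ for $|x|\ge cs$. The norm in question at $t=s$ is then at most $Cs^{-K\delta/2}$. Negative times are analogous.
\end{proof}

Given $R$, fix $c'\in(c,1)$ and define a weight $F_t$ by
\[
e^{F_t(x)}=\la t\ra^{-3/2}+\exp\big(-\tfrac18\dist(x,\{|y|\ge c'|t|\})\big).
\]
Part (ii), \eqref{smallT} and interpolation give
\begin{equation}\label{maxvel}
\|T_j^{1/8}e^{F_t(x_j)}e^{-iHt}Q_R\|\le C\la t\ra^{-3/2}.
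\end{equation}
Any uniformly bounded function of $(t,x)$ which is $O(\la t\ra^{-3/2})$ for $|x|\le c'|t|$ is dominated by $Ce^{F_t}$.

For $f\in\h_\om$, the function $\alpha_f(t,x)=-2\operatorname{Im}\la G_x,f_t\ra$ is a smooth, divergence-free solution of the wave equation, and $W(f_t)^*A(x)W(f_t)=A(x)+\alpha_f(t,x)$. Let $T_\alpha=((\Pi+\alpha)^2+1)^{1/2}$ and
\[
W_t(f)=e^{iHt}W(f_t)e^{-iHt},\qquad B_f(t)=\sum_j(T_{j,\alpha_f(t)}-T_j).
\]
If also $\om f\in\h_\om$, then $W_t(f)$ has norm at most $C(1+\|\om^{1/2}f\|)$ on $\cQ$. By \eqref{cmpa}, we have on $\cQ$
\begin{equation}\label{dW}
\tfrac{d}{dt}W_t(f)=iW_t(f)\,e^{iHt}B_f(t)e^{-iHt}.
\end{equation}

Let $\mathfrak d$ consist of all $\om^{-1/2}\hat v+i\om^{1/2}\hat v'$, where $v,v'$ are curls of real vector fields in $C_0^\infty$. This real space is dense in $\h_\om$ and invariant under $f\mapsto f_t$. For $f,g\in\mathfrak d$, Huygens' principle gives $\operatorname{Im}\la f,g_t\ra=0$ for large $|t|$. It also gives, with $\mu>0$ determined by the decay of $\varrho$,
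\begin{equation}\label{huy}
|\alpha_f(t,x)|\le C\la t\ra^{-1}e^{-\mu||x|-|t||}.
\end{equation}

\begin{lemma}\label{lem:as}
(i) For $f\in\h_\om$, the operators $W_t(f)$ converge as $t\to\pm\infty$, in the norm of maps $\cQ\to\cH$. The limits $W_\pm(f)$ satisfy the Weyl relations, and $e^{-iHt}W_\pm(f)e^{iHt}=W_\pm(f_t)$.

(ii) For $E'<\Sigma$ and $f,g\in\mathfrak d$ there are $C,c>0$ such that
\[
\|[W_+(f),W_-(g_{-t})]\,1(H\le E')\|\le Ce^{-ct},\qquad t\ge0.
\]
\end{lemma}

\begin{proof}
Let $f\in\mathfrak d$, $s,t\ge0$ and $v=\zeta_{t+s}\xi_t$, with $\mu$ small. By \eqref{huy} and \eqref{cmpa}, the contribution of one electron to $\|B_{f_s}(t)\xi_t\|$ is at most
\[
C\la t\ra^{-1}\|T^{1/8}v\|\le C\la t\ra^{-1}\|T^{1/4}v\|^{7/10}\,\|v\|^{1/4}\,\|T^{-1}v\|^{1/20}.
\]
The first norm on the right is at most $C\|\xi\|_\cQ$. The last factor lies in $L^{40}(dt)$ by Lemma~\ref{lem:prop}(i). For $s=0$, H\"older's inequality and \eqref{dW} give $\|(W_+(f)-W_t(f))\xi\|\le C\la t\ra^{-1/40}\|\xi\|_\cQ$. Negative times are analogous, and \eqref{Wcont} extends the convergence to $\h_\om$. The algebraic relations pass to the limit.

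Lemma~\ref{lem:prop}(i) also gives $\|v\|\le2e^{-\mu s}\|e^{\mu r}\xi\|$. Therefore
\[
\|(W_\pm(f_{\pm s})-W(f_{\pm s}))\xi\|\le Ce^{-\mu s/4}\Big(\|\xi\|_\cQ+\sum_j\|e^{\mu r(x_j)}\xi\|\Big).
\]
Apply this to $\phi\in\Ran1(H\le E')$, to $W(f_s)\phi$ and to $W(g_{-s})\phi$, using Proposition~\ref{prop:loc}. Since $[W(f_s),W(g_{-s})]=0$ for large $s$, we find $\|[W_+(f_s),W_-(g_{-s})]\phi\|\le Ce^{-\mu s/4}\|\phi\|$. Conjugation with $e^{iHs}$, $s=t/2$, gives (ii).
\end{proof}

Let $J(g)=\sum_jJ_j(g)$, with $J_j$ as in Lemma~\ref{lem:cmp}. Linearizing \eqref{dW} in $f$ and taking the antilinear part, we obtain for $\psi\in\cQ$
\begin{equation}\label{heis}
\ba\psi_t=e^{-i(H+\om)(t-t')}\ba\psi_{t'}-i\int_{t'}^te^{-i(H+\om)(t-s)}J(G)\psi_s\,ds .
\end{equation}
The vectors $\om^{1/2}e^{i(H+\om)t}\ba\psi_t$ are bounded. They converge weakly to $\om^{1/2}\ba_\pm\psi$, where $\ba_\pm$ are the annihilation operators of $W_\pm$. In particular, the outgoing energy satisfies
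\[
\cE(\psi):=\|\om^{1/2}\ba_+\psi\|^2\le C\|\psi\|_\cQ^2 .
\]
The Riemann-Lebesgue lemma shows that, for $f\in\h_\om$,
\begin{equation}\label{RL}
\|a_\pm(f)\psi_t\|=\|a_\pm(f_{-t})\psi\|\longrightarrow0\qquad(t\to\infty).
\end{equation}

\section{NON-RADIATING SEQUENCES}\label{sec:rig}

In this section $n\ge1$, condition (B$_n$) holds, and $E<E'<\Sigma$. The operator $H=H_n$ acts in $\cH_n\otimes\cK$, where $\cK$ is an auxiliary Hilbert space.

Let $\cZ=1+X^2+P^2+H_f$. A bounded set is \emph{tight} if $\|1(\cZ>R)\xi\|\to0$ uniformly on it, as $R\to\infty$. By \eqref{smallT}, it suffices that the set be bounded in $\cQ$ and that $\|1_{|X|>R}\xi\|\to0$ uniformly. Thus $Q_R$ and $1(H\le E')$ map bounded sets to tight sets. Moreover, $Q_R\to1$ uniformly on tight sets.

A bounded operator is \emph{tame} if it and its adjoint preserve tightness. The tame operators form a $C^*$-algebra. It contains $e^{itH}$, $e^{itH_f}$, $W(f)$, $W_\pm(f)$ and all bounded operators on the electron space. By Lemma~\ref{lem:res} it contains the resolvents of $T^2$. Hence it contains those of $T^2+w$, and the operators $T_w-T$ of Lemma~\ref{lem:cmp}.

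Fix a free ultrafilter $\cU$ on $\mathbb N$. The tight sequences $(\xi_\ell)$, with the inner product $\lim_\cU\la\xi_\ell,\eta_\ell\ra$, define a Hilbert space $\hat\cH$. Tame operators act on it termwise. A bounded family of them which converges uniformly on tight sets converges strongly on $\hat\cH$. In particular, $e^{-itH}$ is a continuous group on $\hat\cH$, whose generator we again call $H$. Since $X^2+P^2$ has a compact resolvent, $\hat\cH=L^2_{\rm a}(\R^{3n})\otimes\hat\cF$, where $\hat\cF$ is built from the $H_f$-tight sequences in $\cF\otimes\cK$.

Let $\cL\subset\hat\cH$ be the closure of the set of bounded sequences in $\Ran1(H\le E')$, and put
\[
\cX=\overline{\operatorname{span}}\{W_+(f)W_-(g)\phi:\ f,g\in\h_\om,\ \phi\in\cL\}.
\]
Both spaces are invariant under $e^{itH}$. We call $\Psi\in\hat\cH$ \emph{non-radiating} if, for both signs and all $f\in\h_\om$,
\[
\la\Psi,W_\pm(f)\Psi\ra=e^{-\|f\|^2/2}\|\Psi\|^2 .
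\]
These vectors are the common vacua of $W_+$ and $W_-$. They form a closed subspace invariant under $e^{itH}$. For each sign, $\Psi\otimes W(f)\Omega\mapsto W_\pm(f)\Psi$ extends to an isometry which intertwines $H\otimes1+1\otimes H_f$ with $H$.

\begin{lemma}\label{lem:cross}
If $\Psi$ is non-radiating and has spectral support in $[E'',\infty)$ with $E''>E'$, then $\Psi\perp\cX$.
\end{lemma}

\begin{proof}
Let $f,g\in\mathfrak d$ and $\phi\in\cL$. Consider the bounded functions
\begin{align*}
h_1(t)&=\la\Psi,W_+(f)W_-(g_{-t})\phi\ra=\la W_+(-f)\Psi,\,e^{iHt}W_-(g)e^{-iHt}\phi\ra,\\
h_2(t)&=\la\Psi,W_-(g_{-t})W_+(f)\phi\ra=\la W_-(-g_{-t})\Psi,\,W_+(f)\phi\ra .
\end{align*}
By the isometry above, $W_+(-f)\Psi$ has spectral support in $[E'',\infty)$. Hence $h_1$ contains only frequencies $e^{i\nu t}$ with $\nu\ge E''-E'$. The vector $W_-(-g_{-t})\Psi$ corresponds to $\Psi\otimes e^{iH_ft}W(-g)\Omega$, so $h_2$ contains only frequencies $\nu\le0$.

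By Lemma~\ref{lem:as}(ii), $h=h_1-h_2$ decays exponentially as $t\to+\infty$. Thus $\int h(t)e^{-izt}dt$ is holomorphic for $0<\operatorname{Im}z<c$. Its distributional boundary value vanishes on $(0,E''-E')$, so $h=0$. Since $h_1$ and $h_2$ have disjoint spectra, both vanish. We conclude by the density of $\mathfrak d$.
\end{proof}

For a bounded real function $w(x)$ with $T^2+w\ge c>0$, put
\[
T_w=(T^2+w)^{1/2},\qquad B_w=\sum_j(T_{j,w}-T_j),\qquad H_w=H+B_w .
\]
The operator $B_w$ is bounded. Let $\cN$ be the von Neumann algebra on $\hat\cH$ generated by all $e^{itH_w}$ with bounded continuous $w\ge0$.

\begin{lemma}\label{lem:control}
$\cN\cL\subset\cX$.
\end{lemma}

\begin{proof}
Call a bounded real function $w(t,x)$ \emph{admissible} if $t\mapsto w(t)\in L^\infty$ is piecewise continuous and integrable, and $T^2+w(t)\ge c>0$. Put $\tilde B_w(t)=e^{iHt}B_{w(t)}e^{-iHt}$. The Dyson series of $i\dot u=\tilde B_w(t)u$ converges in norm and defines tame propagators. Let $S(w)$ be the propagator from $-\infty$ to $+\infty$. Call $w$ \emph{reachable} if $S(w)\cL\subset\cX$. Formula \eqref{sqrt} yields two closure properties.

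(a) Let $w_1,w_2\ge0$ be admissible. The set of $z\in\R^2$ for which $z_1w_1+z_2w_2$ is admissible is open and convex, and $S(z_1w_1+z_2w_2)$ is real analytic on it. So reachability on a non-empty open subset implies reachability on the whole set.

(b) Let $w_i,w\ge0$ be admissible, with a common integrable bound on $\|w_i(t)\|_\infty$. If $w_i(t)\to w(t)$ locally uniformly for almost every $t$, then $S(w_i)\to S(w)$ strongly on $\hat\cH$.

We shall also use that
\begin{equation}\label{osc}
T^{-1}e^{ik\cdot x}\to0\quad\text{uniformly on tight sets, as }|k|\to\infty .
\end{equation}
Indeed, $ke^{ik\cdot x}=[\Pi,e^{ik\cdot x}]$ gives $\|T^{-1}e^{ik\cdot x}T^{-1}\|\le2/|k|$.

\emph{Step 1: superpositions of light rays.} Let $h\ge0$ be continuous on $\R^3\times S^2$ with $h(x,\theta)\le C\la x\ra^{-4}$. We show that
\[
w(t,x)=\int_{S^2}h(x-t\theta,\theta)\,d\theta
\]
is reachable. It is admissible, since $\|w(t)\|_\infty\le C\la t\ra^{-2}$.

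Let $u(t)$ solve $i\dot u=\tilde B_wu$ with $u(-\infty)=\phi\in\Ran1(H\le E')$ and $\|\phi\|\le1$. Differentiating $W_t(f)Q_Ru(t)$ with \eqref{dW}, we find
\begin{multline*}
\|W_+(f)Q_Ru(\infty)-W_-(f)Q_R\phi\|\\
\le\int\|(B_f(t)-B_{w(t)})e^{-iHt}Q_R\|\,dt+\int\|[\tilde B_w(t),Q_R]u(t)\|\,dt .
\end{multline*}
As $R\to\infty$, the last integral tends to zero uniformly in $\phi$, by tightness and dominated convergence. It thus suffices to make the first integral arbitrarily small, for fixed $R$, by the choice of $f$.

We first replace $w$ by a finite sum
\[
w'(t,x)=\tfrac12\sum_{i=1}^Ib_i(x-t\theta_i)^2,\qquad b_i\text{ real},\quad\hat b_i\in C_0^\infty .
\]
To this end take Riemann sums in $\theta$, and approximate the square roots of their terms in the norm $\sup\la x\ra|\cdot|$. The resulting functions $w'$ converge to $w$ locally uniformly. They are uniformly bounded, and uniformly $O(\la t\ra^{-2})$ for $|x|\le c'|t|$. By \eqref{cmpw}, \eqref{maxvel} and dominated convergence, $\int\|(B_{w'(t)}-B_{w(t)})e^{-iHt}Q_R\|dt\to0$.

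Now fix $w'$. Choose unit vectors $\epsilon_i\perp\theta_i$ and distinct numbers $c_i>0$. For large $\kappa$ let
\[
\alpha_\kappa(t,x)=\operatorname{Re}\sum_i(2\pi)^{-3/2}\int e^{ik\cdot x-i|k|t}P_k\epsilon_i\,\hat b_i(k-c_i\kappa\theta_i)\,dk .
\]
Since $e\hat\varrho$ has no zeros, $\alpha_\kappa=\alpha_f$ for some $f\in C_0^\infty(\R^3\setminus\{0\})$. The waves $\alpha_\kappa$ are uniformly bounded. Integration by parts in the direction $\theta_i$ shows that they are uniformly $O(\la t\ra^{-2})$ for $|x|\le c'|t|$. By \eqref{cmpa} and \eqref{maxvel}, the norm $\|(B_f(t)-B_{w'(t)})e^{-iHt}Q_R\|$ therefore has an integrable bound independent of $\kappa$. For fixed $t$ we have, uniformly in $x$,
\[
\alpha_\kappa=\sum_i\epsilon_ib_i(x-t\theta_i)\cos\big(c_i\kappa(\theta_i\cdot x-t)\big)+O(\kappa^{-1}).
\]
Thus $\alpha_\kappa$ and $\alpha_\kappa^2-w'$ are, up to $O(\kappa^{-1})$, finite sums of fixed bounded functions times plane waves with diverging wave vectors. By \eqref{sqrt},
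\[
T_{\alpha_\kappa}-T_{w'}=\frac1\pi\int_0^\infty(T_{\alpha_\kappa}^2+\lambda)^{-1}\big(2\alpha_\kappa\cdot\Pi+\alpha_\kappa^2-w'\big)(T_{w'}^2+\lambda)^{-1}\sqrt\lambda\,d\lambda .
\]
Apply this to $e^{-iHt}Q_R$. The integrand is $O(\la\lambda\ra^{-17/16})$ uniformly in $\kappa$. For each $\lambda$ it tends to zero in norm, by \eqref{osc}. Here we use that $(T_{\alpha_\kappa}^2+\lambda)^{-1}T$ is uniformly bounded, and that $\Pi(T_{w'}^2+\lambda)^{-1}$ preserves tightness by Lemma~\ref{lem:res}. Dominated convergence in $\lambda$ and $t$ completes the step.

\emph{Step 2: space-like frequencies.} Let $w(t,x)=\int e^{i(k\cdot x+\nu t)}\hat w(\nu,k)\,d\nu\,dk$ be admissible, with $\hat w\in C_0^\infty(\{|\nu|<|k|\})$. Then $w$ has the form of Step 1 with the real Schwartz function
\[
h(x,\theta)=\frac1{2\pi}\int e^{ik\cdot x}|k|\,\hat w(-\theta\cdot k,k)\,dk .
\]
Splitting $h$ into its positive and negative parts and using (a), we see that $w$ is reachable.

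\emph{Step 3: all frequencies.} Let $b(t,x)$ be real with $\hat b\in C_0^\infty(\R^4)$ and $\|b\|_\infty+\|\nabla b\|_\infty\le1/10$. With $x^1$ the first coordinate, put
\[
w_\kappa=\kappa b\cos(\kappa x^1),\qquad w_\infty=-b^2/2 .
\]
We have $w_\kappa=i[\Pi^1,b\sin(\kappa x^1)]-\partial_1b\,\sin(\kappa x^1)$. Hence, for all $\kappa\le\infty$,
\[
|\la v,w_\kappa(t)v'\ra|\le\|b(t)\|_{C^1}\big(\|Tv\|\|v'\|+\|v\|\|Tv'\|\big),
\]
and $\frac12T^2\le T^2+w_\kappa\le\frac32T^2$. By Step 2, $w_\kappa$ is reachable for large finite $\kappa$. Writing $\cR^\kappa_\lambda=(T^2+w_\kappa+\lambda)^{-1}$, we also get
\begin{equation}\label{dom}
\|T^{-1/4}(\cR^\kappa_\lambda-\cR_\lambda)T^{-1/4}\|\le C\|b(t)\|_{C^1}\la\lambda\ra^{-13/8},
\end{equation}
and a similar bound for $\partial_t\cR^\kappa_\lambda$. By \eqref{sqrt} and \eqref{smallT}, $B_{w_\kappa(t)}$ is infinitesimally form bounded with respect to $H$, uniformly in $\kappa$ and $t$. The form norm of its time derivative on $\cQ$ has an integrable bound independent of $\kappa$. Gronwall's inequality for the energy shows that the propagators are bounded on $\cQ$, uniformly in $\kappa$ and time.

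Next we show that $\cR^\kappa_\lambda\to\cR^\infty_\lambda$ uniformly on tight sets. Let $v=\cR_\lambda^\infty\xi$ and $c_\kappa=-\kappa^{-1}b\cos(\kappa x^1)$. A computation gives
\begin{align*}
(T^2+w_\kappa+\lambda)(1+c_\kappa)v={}&\xi-2\sin(\kappa x^1)\big(ib\,\Pi^1v+\partial_1b\,v\big)\\
&-\tfrac12b^2\cos(2\kappa x^1)v+O(\kappa^{-1})\|\xi\| .
\end{align*}
Applying $\cR^\kappa_\lambda$ and using \eqref{osc} proves the claim.

In Duhamel's formula for $S(w_\kappa)-S(w_\infty)$ we let $B_{w_\kappa}-B_{w_\infty}$ act on the solution for $w_\infty$, and we test against sequences bounded in $\cQ$. Dominated convergence, with \eqref{dom}, shows that $S(w_\kappa)\phi\to S(w_\infty)\phi$ weakly in $\hat\cH$ for $\phi\in\cL$. So $-b^2/2$ is reachable for all small $b$. By (a), $b^2$ is reachable for every real $b$ with $\hat b\in C_0^\infty(\R^4)$.

\emph{Step 4.} By (b), every step function of $t$ with compact support and bounded continuous values $w_i\ge0$ is reachable. Thus
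\[
e^{-is_mH_{w_m}}\cdots e^{-is_1H_{w_1}}\cL\subset\cX\qquad\text{for }s_1,\dots,s_m>0 .
\]
Each $H_{w_i}$ is bounded below, so the product is holomorphic in each $s_i$ in the lower half-plane. As in the Reeh-Schlieder theorem, the inclusion extends to all real $s_i$. These products span a strongly dense subalgebra of $\cN$.
\end{proof}

\begin{lemma}\label{lem:irr}
$\cN$ contains all bounded operators on $L^2_{\rm a}(\R^{3n})$ and all $W(f)$, $f\in\h_\om$.
\end{lemma}

\begin{proof}
Let $C$ commute with $\cN$. Let $\mathcal D$ be the dense set of sequences for which $\cZ\xi_\ell$ is bounded. For symmetric $B$ with $B\cZ^{-1}$ bounded, write $B\sim C$ if $\la B\xi,C\eta\ra=\la C^*\xi,B\eta\ra$ for $\xi,\eta\in\mathcal D$. Here the inner products are limits along $\cU$. This relation is linear in $B$. It survives limits in which $B\xi$ converges when tested against $\hat\cH$. It also survives conjugation by tame unitaries which preserve $\mathcal D$ and commute with $C$. For a continuous tame group $e^{isB}$, commutation with $C$ implies $B\sim C$. The converse holds if the group preserves $\mathcal D$, as one sees by differentiating $\la e^{isB}\xi,Ce^{isB}\eta\ra$.

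Thus $H\sim C$ and $B_w\sim C$. Take $w=M^2-1+F$ with real $F\in C_0^\infty(\R^3)$, and let $M\to\infty$. On $\mathcal D$ we have $T_w-M=(T_w+M)^{-1}(\Pi^2+F)\to0$, so $\sum_jT_j\sim C$. Hence $\sum_jT_{j,w}\sim C$. Since $2M(T_w+M)^{-1}\to1$ uniformly on tight sets, it follows that
\[
\sum_j\big(\Pi_j^2+F(x_j)\big)\sim C .
\]
In particular $C$ commutes with all $\sum_jF(x_j)$, and hence with all bounded symmetric functions of $X$. Subtracting the potentials and $\sum_jT_j$ from $H$, we get $H_f\sim C$. So $C$ commutes with $e^{itH_f}$.

Conjugating $\sum_j\Pi_j^2$ with $e^{i\sum_jF(x_j)}$ and then with $e^{itH_f}$ gives
\[
\sum_j\{p_j,\nabla F(x_j)\}+2\sum_j\nabla F(x_j)\cdot\Phi(e^{i\om t}G_{x_j})\sim C .
\]
The time average of $e^{i\om t}G_x$ tends to zero in $\h_\om$, uniformly in $x$. Hence each of the two sums satisfies the relation separately.

Consider a partial matrix element of $C$ between two $H_f$-bounded sequences in $\hat\cF$. It commutes with the symmetric functions, so it is multiplication by a symmetric function $c(X)$. The first sum gives $\sum_j\nabla F(x_j)\cdot\nabla_jc=0$ in the sense of distributions, on the connected set where the $x_j$ are distinct. Since $F$ is arbitrary, $c$ is constant. Thus $C=1\otimes C'$.

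Take the expectation of the second sum in a normalized $\varphi\in C_0^\infty\cap L^2_{\rm a}$, with $F$ linear on the support of the one-body density $d$ of $\varphi$. Translating $\varphi$, we find $\Phi(f)\sim C$ for all multiples $f$ by real numbers of the columns of
\[
e^{i\om t-ik\cdot y}\,\hat d(k)\,G_0(k),\qquad t\in\R,\ y\in\R^3 .
\]
These $W(f)$ preserve $\mathcal D$, so they commute with $C$. The function $\hat d\hat\varrho$ is non-zero almost everywhere. By uniqueness of the Fourier transform in $(t,y)$, the real span of these $f$ is dense in $\h_\om$. Hence $C$ commutes with all $W(f)$, and the bicommutant theorem applies.
\end{proof}

Let $\cC$ be the closed span of $\cN\cL$. For a tight sequence $\Psi$ which is bounded in $\cQ$, define the field energy at infinity,
\[
\far(\Psi)=\lim_{m\to\infty}\lim_\cU\la\Psi_\ell,H_f^{>m}\Psi_\ell\ra .
\]

\begin{proposition}[\textbf{Rigidity}]\label{prop:rig}
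(i) A non-radiating vector with spectral support in $(E',\infty)$ is orthogonal to $\cC$.

(ii) For every $\ve>0$ we have $\dist(\Psi,\cC)^2\le\ve\|\Psi\|^2+C_\ve\far(\Psi)$.

(iii) If $\Psi$ is non-radiating and $\far(\Psi)=0$, then $H\Psi=E\Psi$.
\end{proposition}

\begin{proof}
Part (i) combines Lemmata~\ref{lem:cross} and~\ref{lem:control}.

For (ii) let $\delta>0$. Choose a normalized $\xi$, a finite sum of products of functions in $C_0^\infty$ and occupation number vectors, with $\la\xi,H\xi\ra\le E+\delta$. For large $m$ and all $\vartheta\in\cF(\pi_m^\perp\h)\otimes\cK$ we claim that
\begin{equation}\label{trial}
\la\xi\otimes\vartheta,(H-E)\,\xi\otimes\vartheta\ra\le3\delta\|\vartheta\|^2+C_\delta\la\vartheta,H_f^{>m}\vartheta\ra .
\end{equation}
Indeed, $\sup_x\la x\ra^{-1}\|\pi_m^\perp G_x\|_\om\to0$. So \eqref{cmp} allows us to replace $G$ by $\pi_mG$ in the kinetic energy, both for $\xi\otimes\vartheta$ and for $\xi$. After this replacement the kinetic energy does not act on $\vartheta$. For the field energy we use $\om\le(1+\delta')\pi_m\om\pi_m+C_{\delta'}\tilde\om\pi_m^\perp$ with small $\delta'$.

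Expand $\Psi=\sum_i\eta_i\otimes\vartheta_i$ in a product basis $\eta_i$ of $L^2_{\rm a}\otimes\cF^m$ built from occupation number vectors. The series converges in $\hat\cH$ by tightness. By Lemma~\ref{lem:irr} and \eqref{units}, the operators $|\eta_i\ra\la\eta_i|$ and $|\xi\ra\la\eta_i|$ belong to $\cN$. They therefore commute with the projection $C$ onto $\cC^\perp$. Since $C\cL=0$,
\[
\|C\Psi\|^2=\sum_i\|C(\xi\otimes\vartheta_i)\|^2\le\frac1{E'-E}\sum_i\lim_\cU\la\xi\otimes\vartheta_{i,\ell},(H-E)\,\xi\otimes\vartheta_{i,\ell}\ra .
\]
Insert \eqref{trial} and let $m\to\infty$.

In (iii), part (ii) gives $\Psi\in\cC$. The space $\cC$ is invariant under $e^{itH}$, so $1(H>E')\Psi\in\cC$. This vector is non-radiating, hence zero by (i). Finally let $E'\searrow E$.
\end{proof}

\section{RELAXATION OF THE RESIDUAL ION}\label{sec:relax}

We need a soft photon bound as in \cite{BFS,GLL}. Put $\bar x=\sum_jx_j$ and
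\[
\bb=\ba+i\bar x\cdot G_0,\qquad J'=J(G-G_0)-i\om\,\bar x\cdot G_0 .
\]
Since $J(G_0)=G_0\cdot i[H,\bar x]$, equation \eqref{heis} holds with $\bb,J'$ in place of $\ba,J(G)$, for states of energy at most $E'<\Sigma$.

\begin{lemma}\label{lem:soft}
Let $E<E'<\Sigma$, $0\le\delta\le E'-E$ and $\phi\in\Ran1(H\le E+\delta)$. For every $\epsilon>0$,
\[
\|1_{\om\ge\epsilon}\ba\phi\|\le(C+C_\epsilon\delta)\|\phi\|,
\]
where $C$ does not depend on $\epsilon$.
\end{lemma}

\begin{proof}
The differential form of \eqref{heis} is $(H-E+\om)\bb\phi=\bb(H-E)\phi-J'\phi$. We have $\|\om^{-1}(G_x-G_0)\|\le C|x|$. Proposition~\ref{prop:loc} and \eqref{Jb} thus give $\|\om^{-1}J'\phi\|+\|(\bb-\ba)\phi\|\le C\|\phi\|$. Moreover, $\|1_{\om\ge\epsilon}\bb(H-E)\phi\|\le C_\epsilon\delta\|\phi\|$.
\end{proof}

Let $1_{n,R}$ be the indicator function of the set where $|x_1|,\dots,|x_n|\le R$ and $|x_{n+1}|,\dots,|x_N|>R$.

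\begin{theorem}[\textbf{Relaxation of the residual ion}]\label{thm:relax}
Let $e\neq0$ and $0<\gamma\le2/\pi$, and assume {\rm(B$_n$)} for $1\le n\le N$. Let $\psi\in\cH_N$ be any normalized vector. Then every sequence of times tending to infinity has a subsequence $(t_\ell)$ with the following property. There are radii $R_\ell\to\infty$ and non-negative trace class operators $\sigma_n$ on $\cH_n$, $0\le n\le N$, such that
\[
\Ran\sigma_n\subset\ker(H_n-E_n),\qquad\sum_{n=0}^N\tr\sigma_n=1,
\]
and
\begin{equation}\label{main}
\binom Nn\big\la1_{n,R_\ell}\psi_{t_\ell},\,(B\otimes W(f))\,1_{n,R_\ell}\psi_{t_\ell}\big\ra\longrightarrow\tr\big[\sigma_n\,(B\otimes W(f))\big]
\end{equation}
for all $f\in\h_\om$ and all bounded operators $B$ on $L^2_{\rm a}(\R^{3n})$, acting on the first $n$ electrons. The radii may be replaced by any smaller ones tending to infinity. The statements about a single $\sigma_n$ require only {\rm(B$_n$)} for that $n$.
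\end{theorem}

\begin{proof}
We may assume that $\psi$ has bounded energy. In general one selects the subsequence and the radii simultaneously for a sequence of such vectors converging to $\psi$. The corresponding operators $\sigma_n$ are then Cauchy in trace norm, by \eqref{main} and Kaplansky's density theorem.

\emph{Step 1: choice of scales.} Pass to a subsequence along which the law of $|x_1|$ in $\psi_{t_\ell}$ converges vaguely. Let $R_\ell\to\infty$ so slowly that the mass of $[0,R_\ell]$ converges to the mass of the limit. For any $\rho_\ell\to\infty$, the probability of finding an electron in $\rho_\ell\le|x|\le R_\ell$ then tends to zero. Fix $n$, and for $\rho_\ell\le R_\ell/8$ put
\[
\chi^\ell=\prod_{i\le n}\chi(x_i/\rho_\ell)\prod_{j>n}\big(1-\chi(2x_j/R_\ell)\big).
\]
Then $(\chi^\ell-1_{n,R_\ell})\psi_{t_\ell}\to0$. The sequence $\chi^\ell\psi_{t_\ell}$ is bounded in $\cQ$, and tight in the first $n$ electrons. Thus, along a further subsequence, the reduced density matrices of $1_{n,R_\ell}\psi_{t_\ell}$ on $L^2_{\rm a}(\R^{3n})\otimes\cF^m$ converge in trace norm, for every $m$. We call the limits $\sigma^{(m)}$ and regard them as operators on $\cH_n$, with the other modes empty. We may also assume that $\|a(e_\nu)\psi_{t_\ell}\|^2$ converges to some $n_\nu$ for every $\nu$. Then $\sum_\nu\tilde\om_\nu n_\nu<\infty$.

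Let $m_\ell\to\infty$ so slowly that the following quantities tend to zero:
\begin{itemize}
\item the trace distance of $\sigma^{(m_\ell)}$ from the $\ell$-th reduced density matrix on $L^2_{\rm a}\otimes\cF^{m_\ell}$;
\item $\sum_{\nu\le m_\ell}\tilde\om_\nu\,\big|\|a(e_\nu)\psi_{t_\ell}\|^2-n_\nu\big|$;
\item $\sup_{|x|\ge R_\ell/4}\|\pi_{m_\ell}e^{i\om s}G_x\|_\om$, locally uniformly in $s$.
\end{itemize}
Then let $\rho_\ell\to\infty$ so slowly that $\sup_{|x|\le4\rho_\ell}\|\pi_{m_\ell}^\perp e^{i\om s}G_x\|_\om\to0$, locally uniformly in $s$.

\emph{Step 2: absence of radiation.} By \eqref{comm}, $[\chi^\ell,e^{-iHs}]\to0$ in norm. Lemma~\ref{lem:as}(i) then gives $[\chi^\ell,W_\pm(v)]\psi_{t_\ell}\to0$ for every $v$. Let $P_\pm^f$ be the vacuum projection of the mode $f$ in the representation $W_\pm$. By \eqref{RL}, $(1-P^f_\pm)\psi_{t_\ell}\to0$. By \eqref{units}, the same is true for $\chi^\ell\psi_{t_\ell}$. Hence
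\begin{equation}\label{nonrad}
\la\chi^\ell\psi_{t_\ell},W_\pm(f)\chi^\ell\psi_{t_\ell}\ra-e^{-\|f\|^2/2}\|\chi^\ell\psi_{t_\ell}\|^2\longrightarrow0 .
\end{equation}

\emph{Step 3: decoupling.} We move the distant photons to a second Fock space, in the manner of \cite{DG}. With $\pi=\pi_{m_\ell}$ let
\[
u_\ell=\begin{pmatrix}\pi&\pi^\perp\\ \pi^\perp&\pi\end{pmatrix},\qquad
y_\ell(s)=\Gamma(u_\ell(s))\big(\chi^\ell\psi_{t_\ell+s}\otimes\Omega\big).
\]
We regard $y_\ell(s)$ as a vector in $\cH_n\otimes\cK$, where $\cK=L^2(\R^{3(N-n)})\otimes\cF$. Since $u_\ell$ commutes with $\tilde\om$, these vectors are bounded in the form norm.

Up to an error $O(\rho_\ell^{-1})$, the function $y_\ell$ solves the Schr\"odinger equation of $N$ electrons coupled to $\cF\otimes\cF$ through $u_\ell(s)(G_x\oplus0)$. By Step 1, this coupling function is $G_x\oplus0+o(1)$ for $|x|\le4\rho_\ell$, and $0\oplus G_x+o(1)$ for $|x|\ge R_\ell/4$. We compare with
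\[
H'=H_n\otimes1+1\otimes H_{N-n}.
\]
On the support of $\chi^\ell$, the potential between the two groups of electrons tends to zero. To each kinetic energy we apply \eqref{cmp}, taking for $8F$ the distance from the support of the corresponding factor of $\chi^\ell$. Then $e^Fy_\ell=y_\ell$, and the supremum in \eqref{cmp} tends to zero. Consequently
\[
\tfrac{d}{ds}\la e^{-iH's}y_\ell(0),y_\ell(s)\ra\to0
\]
locally uniformly in $s$. Also $\|y_\ell(s)\|-\|y_\ell(0)\|\to0$. Hence $y_\ell(s)-e^{-iH's}y_\ell(0)\to0$.

Conjugation with $\Gamma(u_\ell(s))$ turns $W(f_s)\otimes1$ into $W((\pi f)_s)\otimes W((\pi^\perp f)_s)$. Let $W^{(n)}$ and $W^{(N)}$ refer to $H_n$ and $H_N$. Using \eqref{Wcont}, we obtain for every $s$
\[
\la y_\ell(0),W^{(n)}_s(f)y_\ell(0)\ra-\la\chi^\ell\psi_{t_\ell},W^{(N)}_s(f)\chi^\ell\psi_{t_\ell}\ra\longrightarrow0 .
\]
By the norm convergence in Lemma~\ref{lem:as}(i), the same holds for $s=\pm\infty$. In view of \eqref{nonrad}, the tight sequence $\Psi=(y_\ell(0))$ is non-radiating for $H_n$. For $n=0$ this already says that every $\sigma^{(m)}$ is a multiple of the vacuum. For $n\ge1$, Step 1 gives
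\[
\la y_\ell(0),H_f^{>m}y_\ell(0)\ra\le\sum_{\nu>m}\tilde\om_\nu n_\nu+o(1).
\]
So $\far(\Psi)=0$, and Proposition~\ref{prop:rig}(iii) yields $H_n\Psi=E_n\Psi$.

\emph{Step 4: the limit lies in Fock space.} We can now represent $\Psi$ by vectors $\phi_\ell\in\Ran1(H_n\le E_n+\delta_\ell)$ with $\lim_\cU\delta_\ell=0$. Their reduced density matrices on $L^2_{\rm a}\otimes\cF^m$ converge to $\sigma^{(m)}$ along $\cU$. Lemma~\ref{lem:soft} and Fatou's lemma give $\tr[\sigma^{(m)}d\Gamma(1)]\le C$, uniformly in $m$.

The $\sigma^{(m)}$ are partial traces of one another. The uniform bound therefore makes them Cauchy in trace norm; let $\sigma$ be the limit. By Step 1, the reduced density matrices of $y_\ell(0)$ on $\cH_n$ converge to $\sigma$. Thus $\tr[\sigma g(H_n)]=g(E_n)\tr\sigma$ for $g\in C_0^\infty(\R)$, that is, $\Ran\sigma\subset\ker(H_n-E_n)$.

With $\sigma_n=\binom Nn\sigma$, we have \eqref{main} for $f\in\bigcup_m\h^m$, and by \eqref{Wcont} for all $f\in\h_\om$. The traces add up to one by permutation symmetry. Smaller radii give the same limits by Step 1.
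\end{proof}

\begin{remark}
By Proposition~\ref{prop:bind}, the theorem is unconditional for $N=1$. It is also unconditional for $N<Z+1$, $0\le U\le\gamma/(Z|x|)$ and small $e\ne0$. If $\psi$ has energy below $\Sigma_N$, then $\tr\sigma_N=1$. So the proof also shows that (B$_N$) implies the existence of a ground state, including at $\gamma=2/\pi$.
\end{remark}

\section{COMPLETENESS IN THE BOUND CHANNEL}\label{sec:ac}

In this section $H=H_N$, and only (B$_N$) is assumed. Put
\[
\cH_+=\overline{\operatorname{span}}\{W_+(f)\phi:\ f\in\h_\om,\ \phi\in\ker(H-E)\}\cong\ker(H-E)\otimes\cF,
\]
and let $P_+$ be the projection onto it. This space reduces $H$ and all $W_+(f)$.

We separate outgoing from incoming photons by the dilation generator $D$, normalized by $e^{i\om s}De^{-i\om s}=D+s\om$. For $\rho\ge0$ let
\[
j_0=(1+e^{D-\rho})^{-1/2},\qquad j_\infty=(1+e^{\rho-D})^{-1/2},\qquad
u=\begin{pmatrix}j_0&-j_\infty\\ j_\infty&j_0\end{pmatrix}.
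\]
Conjugation with $\om^\beta$ shifts $D$ by an imaginary amount of modulus $|\beta|$. Hence $\om^\beta u\,\om^{-\beta}$ is bounded for $|\beta|\le1$, uniformly in $\rho$. As $s\to+\infty$, both $j_0e^{-i\om s}$ and $(u-1)e^{i\om s}$ tend to zero strongly.

\begin{lemma}\label{lem:dil}
Let $\beta>0$ and $g(\om\theta)=\om^{\beta-3/2}\varphi(\om,\theta)$. For a large integer $m$, put $[\varphi]=\max_{i\le m}\sup\la\om\ra^m|(\om\partial_\om)^i\varphi|$. Let $j(\tau)$ be bounded by $C\min(1,e^{(\tau-\rho)/2})$. Then, for $s\ge0$,
\[
\|j_0e^{-i\om s}g\|\le C_\rho[\varphi]\la s\ra^{-\beta},\qquad
\|j(D)e^{i\om s}g\|\le\ve_\rho[\varphi]\la s\ra^{-\beta},
\]
where $\ve_\rho\to0$ as $\rho\to\infty$. The bounds hold in each direction $\theta$ separately.
\end{lemma}

\begin{proof}
The Mellin transform diagonalizes $D$. It turns $e^{\mp i\om s}g$ into
\[
I(\tau)=\int_0^\infty e^{i\tau\log\om\mp i\om s}\,\om^\beta\varphi\,\frac{d\om}\om .
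\]
We integrate by parts $m$ times with the operator $1-\om\partial_\om$. Applied to $e^{\mp i\om s}$ alone, this gives $|I|\le C[\varphi]\la s\ra^{-\beta}\la\tau\ra^m$. For $\pm\tau\le0$ we apply it to the full exponential and gain a factor $(1+|\tau|+\om s)^{-m}$. This gives $|I|\le C[\varphi]\la s\ra^{-\beta}\la\tau\ra^{-1}$. Multiply by the cutoff function and integrate the square over $\tau$.
\end{proof}

\begin{lemma}\label{lem:below}
$\Ran1(H<\Sigma)\subset\cH_+$.
\end{lemma}

\begin{proof}
It suffices to treat normalized $\psi=g(H)\xi$, where $g\in C_0^\infty((-\infty,\Sigma))$, $\xi\in\cQ$ and $\|\ba\xi\|<\infty$. By \eqref{heis}, $\|\ba\xi_t\|\le C\la t\ra$, so that $\|\bb\psi\|<\infty$.

Let $\mathcal G=W(\bar x\cdot G_0)$ be the Pauli-Fierz transformation, and put $\tilde\psi_t=\mathcal G\psi_t$ and $\tilde H=\mathcal GH\mathcal G^*$. Then $\ba\tilde\psi_t=\mathcal G\bb\psi_t$. The operator $\tilde H$ arises from $H$ on replacing $G_x$ by $G_x-G_0$ and adding $\Phi(-i\om\bar x\cdot G_0)+\|\om^{1/2}\bar x\cdot G_0\|^2$. By Propositions~\ref{prop:form} and~\ref{prop:loc}, $\tilde\psi_t$ is bounded in $\cQ$ after multiplication with any power of $(1+X^2)$. The two coupling functions $G_x-G_0$ and $\om G_0$ satisfy the hypothesis of Lemma~\ref{lem:dil} with $\beta=2$, and $[\varphi]$ grows polynomially in $x$. Put
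\[
y_t(s)=\Gamma(u(s))(\tilde\psi_{t+s}\otimes\Omega),
\]
and let $\tau_t$ be the reduced density matrix of $y_t(0)$ on the first factor $\cH_N$.

By \eqref{heis}, \eqref{Jb} and Lemma~\ref{lem:dil},
\[
j_0\bb\psi_t=o(1)-i\int_0^te^{-iHs}j_0e^{-i\om s}J'\psi_{t-s}\,ds\qquad(t\to\infty),
\]
with an integrand $O(\la s\ra^{-2})$. For fixed $s$, the integrand multiplied by $\pi_m^\perp$ tends to zero as $m\to\infty$, uniformly in $t$. Hence
\[
\lim_{m\to\infty}\limsup_{t\to\infty}\tr[\tau_t\,d\Gamma(\pi_m^\perp)]=\lim_{m\to\infty}\limsup_{t\to\infty}\|\pi_m^\perp j_0\bb\psi_t\|^2=0 .
\]
Together with the bounds on energy and position, this makes $(\tau_{t_\ell})$ precompact in trace norm whenever $t_\ell\to\infty$.

Take $(t_\ell)$ and $\sigma_N$ from Theorem~\ref{thm:relax}; here $\tr\sigma_N=1$. The reduced density matrices of $\psi_{t_\ell}$ on any finite set of modes in $\h_\om$ converge to those of $\sigma_N$. Since $\mathcal G$ involves only three modes, the same is true for $\tilde\psi_{t_\ell}$ and $\tilde\sigma=\mathcal G\sigma_N\mathcal G^*$. Testing with $B\otimes W(f)$, we see that $\tau_{t_\ell}$ converges to the partial trace of $\Gamma(u)(\tilde\sigma\otimes|\Omega\ra\la\Omega|)\Gamma(u)^*$. As $\rho\to\infty$, this partial trace tends to $\tilde\sigma$.

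Let $\ve>0$ and $z=(1_{\{E\}}(\tilde H)\otimes1)y_t(0)$. We conclude that $\|z\|^2\ge1-\ve$ if first $\rho$ and then $t=t_\ell$ are large. The form norm of $z$ is bounded independently of $\rho$ and $t$.

Put $z(s)=e^{-iEs}(1\otimes e^{-iH_fs})z$. The function $y_t(s)$ evolves under $\tilde H\otimes1+1\otimes H_f$ with each coupling function $g\oplus0$ replaced by $u(s)(g\oplus0)$. By Lemma~\ref{lem:dil}, applied to $g$ and to $\om^{-1/2}g$, the change has $\|\cdot\|_\om$-norm at most $\ve_\rho\la s\ra^{-3/2}$ times a polynomial in $x$. Using \eqref{cmp} with a polynomial weight $e^F$, we get $|\frac d{ds}\la z(s),y_t(s)\ra|\le C\ve_\rho\la s\ra^{-3/2}$. For large $\rho$, therefore,
\begin{equation}\label{stay}
|\la z(s),y_t(s)\ra|\ge1-2\ve\qquad\text{for all }s\ge0 .
\end{equation}

Finally, consider $z'=\mathcal G\phi\otimes W(f)\Omega$ with $\phi\in\ker(H-E)$. Since $u(s)\to1$ strongly,
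\[
\Gamma(u(s))^*z'(s)=e^{-iEs}\,\mathcal GW((j_\infty f)_s)\phi\otimes W((j_0f)_s)\Omega+o(1)
\]
as $s\to\infty$. The first factor is asymptotic to $\mathcal Ge^{-iHs}W_+(j_\infty f)\phi$. So the part $(1-P_+)\psi$ of $\psi$ contributes $o(1)$ to $\la z'(s),y_t(s)\ra$. By linearity and density the same holds for $z$. Thus \eqref{stay} gives $\|P_+\psi\|\ge1-2\ve$.
\end{proof}

Above the threshold we have no control of the number of soft photons. The next lemma controls their energy.

\begin{lemma}\label{lem:far}
If $\psi$ has bounded energy, then for every $R$
\[
\lim_{m\to\infty}\limsup_{t\to\infty}\la\chi_R\psi_t,H_f^{>m}\chi_R\psi_t\ra\le\cE(\psi).
\]
\end{lemma}

\begin{proof}
Put $\bc=\om^{1/2}\ba$, $\bc_+=\om^{1/2}\ba_+$ and $K_m=\pi_m^\perp(\tilde\om/\om)^{1/2}$. Then $\|K_m\|\le1$ and $K_m\to0$ strongly, and we have to estimate $\|K_m\chi_R\bc\psi_t\|^2$. By \eqref{heis}, $(H+\om)\bc\psi_t$ is bounded. Up to an arbitrarily small error, we may thus replace $\chi_R$ by $\chi_RQ^*$, where $Q=Q_{R'}$ and $R'$ is large.

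Take $\rho=0$ and write $1=j_0^2+j_\infty^2$. We use \eqref{heis} with $t'=0$ for the first term, and with $t'\to\infty$ for the second:
\begin{align*}
Q^*\bc\psi_t={}&Q^*e^{-iHt}\big(j_0^2e^{-i\om t}\bc\psi+j_\infty^2e^{-i\om t}\bc_+\psi\big)\\
&-i\int_0^tQ^*e^{-iHs}J(j_0^2e^{-i\om s}\om^{1/2}G)\psi_{t-s}\,ds\\
&+i\int_0^\infty Q^*e^{iHs}J(j_\infty^2e^{i\om s}\om^{1/2}G)\psi_{t+s}\,ds .
\end{align*}
In the direction $\theta$ we have $e^{\mp i\om s}G_x=e^{\mp i\om(s\pm\theta\cdot x)}G_0$. By Lemma~\ref{lem:dil} with $\beta=3/2$, the arguments of $J$ have norm $O(\la s\ra^{-3/2})$ for $|x|\le c's$. By \eqref{Jb} and \eqref{maxvel}, both integrands are therefore $O(\la s\ra^{-3/2})$.

For fixed $s$, the integrands multiplied by $K_m$ tend to zero as $m\to\infty$, uniformly in $t$. This follows from \eqref{Jb} with a weight $e^F$ comparable to $\la x\ra$, since $x_je^{\pm iHs}Q$ is bounded. Finally, the term containing $\bc\psi$ tends to zero as $t\to\infty$, and the term containing $\bc_+\psi$ has norm at most $\cE(\psi)^{1/2}$.
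\end{proof}

\begin{theorem}[\textbf{Completeness in the bound channel}]\label{thm:ac}
Let $e\ne0$ and $0<\gamma\le2/\pi$, and assume {\rm(B$_N$)}. Then $\Ran1(H<\Sigma)\subset\cH_+$, and
\[
\cH_+^\perp=\big\{\psi\in\cH_N:\ \lim_{t\to\infty}\|1_{|X|\le R}\,\psi_t\|=0\ \text{ for all }R\big\}.
\]
In Theorem~\ref{thm:relax}, $\sigma_N$ does not depend on the subsequence. It is the partial trace over the outgoing photons of $|P_+\psi\ra\la P_+\psi|$. In particular, $\tr\sigma_N=\|P_+\psi\|^2$.
\end{theorem}

\begin{proof}
The first statement is Lemma~\ref{lem:below}. It implies $H\ge\Sigma$ on $\cH_+^\perp$. Fix $R$ and put $q(\psi)=\limsup_{t\to\infty}\|\chi_R\psi_t\|^2$.

Let $\psi\in\cH_+^\perp$ have bounded energy. Choose times $t_\ell$ realizing $q(\psi)$, and carry out Steps 1 and 2 of the proof of Theorem~\ref{thm:relax} with $n=N$. The sequence $\Psi=(\chi^\ell\psi_{t_\ell})$ is tight and non-radiating, with spectral support in $[\Sigma,\infty)$. By Proposition~\ref{prop:rig}(i), $\Psi\perp\cC$. Since $\chi_R\in\cN$, also $\chi_R\Psi=(\chi_R\psi_{t_\ell})$ is orthogonal to $\cC$. Proposition~\ref{prop:rig}(ii) with $\ve=1/2$ and Lemma~\ref{lem:far} now give
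\begin{equation}\label{qE}
q(\psi)\le C\,\cE(\psi),
\end{equation}
with $C$ independent of $\psi$. By continuity, \eqref{qE} holds on $\cQ\cap\cH_+^\perp$.

We now remove the outgoing photons. Let $V_i=|\Omega\ra\la i|$ be the matrix units \eqref{units} of the modes $\h^m$, formed with $W_+$ in place of $W$. They preserve $\cQ\cap\cH_+^\perp$, and $\sum_iV_i^*V_i=1$. We have $e^{-iHt}W_+(v)\psi-W(v_t)\psi_t\to0$, and $\chi_R$ commutes with $W(v_t)$. Hence $q(\psi)\le\sum_iq(V_i\psi)$. The vectors $V_i\psi$ contain no outgoing photon in $\h^m$, and $V_i$ commutes with $a_+(e_\nu)$ for $\nu>m$. So \eqref{qE} yields
\[
q(\psi)\le C\sum_i\cE(V_i\psi)\le2C\sum_{\nu>m}\tilde\om_\nu\|a_+(e_\nu)\psi\|^2 .
\]
The right side tends to zero as $m\to\infty$. By density, $q=0$ on $\cH_+^\perp$.

It remains to consider $\cH_+$. For $\phi\in\ker(H-E)$, the vector $e^{-iHt}W_+(f)\phi$ is asymptotic to $e^{-iEt}W(f_t)\phi$. Hence the electrons in any state of $\cH_+$ stay localized. Moreover, $W(f_t)\to e^{-\|f\|^2/2}$ weakly, so that
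\[
\la W(f_t)\phi,(B\otimes W(v))W(g_t)\phi'\ra\to\la\phi,(B\otimes W(v))\phi'\ra\,\la W(f)\Omega,W(g)\Omega\ra .
\]
The remaining statements follow by linearity and density.
\end{proof}

\appendix
\section{ESTIMATES ON SQUARE ROOTS}\label{app}

We consider one electron and $\Pi=p+\Phi(g_x)+\alpha(x)$. Here $\alpha$ is bounded and real, and $x\mapsto g_x\in\h_\om^3$ is continuous with
\begin{equation}\label{adm}
\sup_x\big(\|g_x\|_\om+\|\om g_x\|_\om\big)\le C_0 .
\end{equation}
The operator $T^2=\Pi^2+1$ is defined by closing its form on $D(p)\cap D(\Theta^{1/2})$, and $\cR_\lambda=(T^2+\lambda)^{-1}$. For two positive operators we have, in the sense of forms,
\begin{equation}\label{sqrt}
T'-T=\frac1\pi\int_0^\infty(\cR_\lambda-\cR'_\lambda)\sqrt\lambda\,d\lambda
=\frac1\pi\int_0^\infty\cR'_\lambda(T'^2-T^2)\cR_\lambda\sqrt\lambda\,d\lambda .
\end{equation}
The use of $H_f+K$ as a weight in the next lemma is taken from \cite{MS}.

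\begin{lemma}\label{lem:res}
For every weight $F$ and $0\le s\le1$,
\[
\|e^F\Theta^s\cR_\lambda\Theta^{-s}e^{-F}\|\le C\la\lambda\ra^{-1},\qquad
\|e^F\Pi\cR_\lambda\xi\|\le C\la\lambda\ra^{-(1+s)/2}\|T^se^F\xi\| .
\]
If $g=G$ and $\alpha=0$, then $\cR_\lambda$ and $\Pi\cR_\lambda$ preserve tight sets.
\end{lemma}

\begin{proof}
We may assume that $F$ is bounded. Let $M=e^F$, or $M=e^F\Theta_K(1+\ve\Theta_K)^{-1}$ with $\Theta_K=H_f+K$. Then $M\Pi M^{-1}=\Pi+\beta$. In the first case $\beta=i\nabla F$. In the second case $\beta$ has the additional term $(1+\ve\Theta_K)^{-1}[H_f,\Phi(g_x)]\Theta_K^{-1}=O(K^{-1/2})$. For large $K$ we thus have $\|\beta\|,\|\beta^*\|\le1/4$. It follows that
\[
\|\cR_\lambda^{1/2}(\Pi\cdot\beta+\beta\cdot\Pi+\beta^2)\cR_\lambda^{1/2}\|\le\tfrac9{16}\la\lambda\ra^{-1/2}.
\]
A Neumann series gives $M\cR_\lambda M^{-1}-\cR_\lambda=\cR_\lambda^{1/2}O(\la\lambda\ra^{-1/2})\cR_\lambda^{1/2}$. Letting $\ve\to0$ and interpolating, we obtain both bounds. We also see that $\Theta\Pi\cR_\lambda\Theta^{-1}$ is bounded.

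For $g=G$ we have $p^2=T^2-1-2A\cdot\Pi+A^2$. Together with a weight $e^F$ comparable to $1+x^2$, this shows that $\cZ\cR_\lambda\cZ^{-1}$ is bounded. Since $\cZ^{1/2}\Pi\cZ^{-1}$ is bounded as well, the last statement follows.
\end{proof}

\begin{lemma}\label{lem:cmp}
Let $F$ be a weight.

(i) If $T,T'$ belong to the coupling functions $g,g'$ and $\ve=\sup_xe^{-F}\|g'_x-g_x\|_\om$, then
\begin{equation}\label{cmp}
|\la z,(T'-T)y\ra|\le C\ve\big(\|T'^{1/4}z\|\,\|\Theta^{1/2}e^Fy\|+\|\Theta^{1/2}z\|\,\|T^{1/4}e^Fy\|\big).
\end{equation}

(ii) If $\alpha$ is smooth, bounded and divergence-free, then with $C$ depending on $\|\alpha\|_\infty$,
\begin{equation}\label{cmpa}
\|(T_\alpha-T)y\|\le C\|e^{-F}\alpha\|_\infty\|T^{1/8}e^Fy\| .
\end{equation}

(iii) If $w(x)$ is bounded and $T_w^2=T^2+w\ge c>0$, then
\begin{equation}\label{cmpw}
\|(T_w-T)y\|\le C\|e^{-F}w\|_\infty\|e^Fy\| .
\end{equation}

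(iv) For $v:\R^3\to\h^3$ define $J(v)=\frac2\pi\int_0^\infty\cR_\lambda\,v_x\cdot\Pi\,\cR_\lambda\sqrt\lambda\,d\lambda$, as a map into $\cH\otimes\h$. With $\ve=\sup_xe^{-F}\|v_x\|$,
\begin{equation}\label{Jb}
\|J(v)y\|\le C\ve\|T^{1/8}e^Fy\|,\qquad\|e^{-F}J(v)y\|\le C\ve\|T^{1/8}y\| .
\end{equation}
\end{lemma}

\begin{proof}
In (i) put $\delta=\Phi(g'_x-g_x)$. The integrand in \eqref{sqrt} is $\sqrt\lambda$ times
\[
\la\Pi'\cR'_\lambda z,\,\delta\,\cR_\lambda y\ra+\la e^{-F}\delta\,\cR'_\lambda z,\,e^F\Pi\cR_\lambda y\ra .
\]
By Lemma~\ref{lem:res}, each term is bounded by $\la\lambda\ra^{-13/8}$ times the right side of \eqref{cmp}. In (ii) we use $T_\alpha^2-T^2=2\alpha\cdot\Pi+\alpha^2$ and Lemma~\ref{lem:res} with $s=1/8$. The integrand is then $O(\la\lambda\ra^{-17/16})$. Parts (iii) and (iv) follow in the same way.
\end{proof}

The last lemma is the source of causality. Its lower bound on the real part is the spinless version of \cite[Lemma~4.3]{KM}. Without a vector potential, a sharp light cone bound for the square root was obtained in \cite{BFG}. The lemma applies in particular to
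\begin{equation}\label{fL}
f_\Lambda=\Lambda\tanh(r/\Lambda),\qquad\Lambda\ge100 .
\end{equation}

\begin{lemma}\label{lem:cone}
(i) If $\eta$ is real and smooth with bounded derivatives, then
\[
\|[T,\eta]\|\le C(\|\nabla\eta\|_\infty+\|\Delta\eta\|_\infty).
\]

(ii) Let $f$ be real, smooth and bounded with bounded derivatives, and suppose $|\nabla f|\le1$ and $|\nabla\Delta f|\le1/2$. Let $0<\mu\le1/2$ and $F=\mu f$. Then $e^FTe^{-F}=L+iY$, where $L$ and $Y$ are self-adjoint and
\[
\|L-T\|\le\mu^2,\qquad\pm Y\le\mu\big(1-\tfrac18T^{-2}\big).
\]
\end{lemma}

\begin{proof}
(i) We have $\|\{\Pi,\nabla\eta\}\xi\|\le c\|T\xi\|$ with $c=2\|\nabla\eta\|_\infty+\|\Delta\eta\|_\infty$. Heinz's inequality gives $\pm\{\Pi,\nabla\eta\}\le cT$. Hence
\[
\pm i[T,\eta]=\pm\frac1\pi\int_0^\infty\cR_\lambda\{\Pi,\nabla\eta\}\cR_\lambda\sqrt\lambda\,d\lambda\le\frac c2 .
\]

(ii) By (i), $L-T$ and $Y$ are bounded. Let $M=\frac12\{\Pi,\nabla F\}$. Comparing real and imaginary parts in $e^FT^2e^{-F}=T^2-|\nabla F|^2+2iM$, as forms on $D(T)$, we get
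\[
L^2=T^2-|\nabla F|^2+Y^2,\qquad LY+YL=2M .
\]
Thus $L^2\ge\Pi^2+3/4$. Deforming $\mu$ to zero, we see that $L$ is positive. Next,
\[
\|\nabla f\cdot\Pi\xi\|^2=\mu^{-2}\|M\xi\|^2+\la\xi,(\tfrac14(\Delta f)^2+\tfrac12\nabla f\cdot\nabla\Delta f)\xi\ra .
\]
Therefore $M^2\le\mu^2(\Pi^2+1/4)\le\mu^2(L^2-1/2)$, and Heinz's inequality gives $\pm M\le\mu(L^2-1/2)^{1/2}$. It follows that
\[
\pm Y=\pm2\int_0^\infty e^{-sL}Me^{-sL}\,ds\le\mu\big(1-\tfrac12L^{-2}\big)^{1/2}\le\mu\big(1-\tfrac14L^{-2}\big).
\]
In particular $\|Y\|\le\mu$, so that $T^2-\mu^2\le L^2\le T^2+\mu^2\le2T^2$. Operator monotonicity gives $\|L-T\|\le\mu^2$ and $L^{-2}\ge\frac12T^{-2}$.
\end{proof}

\end{document}
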